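\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\Ht}{H^1_{\mathrm{tan}}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\en}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\diverge}{div}
\DeclareMathOperator{\sym}{sym}

\title[Sliding drops and the Cox-Voinov law]{Sliding drop solutions to the three-dimensional free boundary Navier-Stokes equations with Navier boundary conditions and the Cox-Voinov law}
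\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we construct traveling wave solutions of the three-dimensional free boundary incompressible Navier-Stokes system that describe a drop sliding along a rigid plane under gravity. The fluid obeys Navier's condition with slip length $\alpha$, and it meets the plane at a prescribed microscopic angle in $(0,\pi)$ along an unknown closed contact line. We show that every nondegenerate solution of the quasi-static sliding drop model is the limit of such waves as $\alpha\to0$. Their speed is of order $1/\log(1/\alpha)$, and the slope of their free surface obeys the Cox-Voinov law along the whole contact line, from the microscopic to the macroscopic scale. We verify nondegeneracy for drops of every size and contact angle on a slightly tilted plane, with a range of tilts independent of $\alpha$.
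\end{abstract}

\maketitle

\section{Introduction}

The theory of viscous traveling surface waves begun by Leoni-Tice \cite{LT} concerns layers of fluid whose free surface stays away from the rigid bottom. In that setting Koganemaru-Tice \cite{KT} proved that Navier slip is a regular perturbation: the waves persist, and they converge to the no-slip waves as the slip length $\alpha$ vanishes. However, the main reason to allow slip in a free surface flow is that the surface may touch the solid. Without slip, a contact line moving with an angle in $(0,\pi)$ dissipates energy at an infinite rate \cite{HS}, so the limit $\alpha\to0$ is singular. Its formal description is the Cox-Voinov law \cite{Cox,Voinov}, according to which viscous stresses bend the surface by a finite angle between the scale $\alpha$ and the scale of the drop. The purpose of this paper is to prove this law for a drop sliding down a plane, starting from the full Navier-Stokes system in three dimensions.

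\subsection{Problem formulation}

Let $\B=\{y\in\R^3:|y|<1,\ y_3>0\}$, with open curved face $\Sp$ and open flat face $\D$. A \emph{drop} is a set $\Omega=\F(\B)$, where $\F$ is a $C^1$ embedding of $\overline\B$ with $\det\nabla\F>0$, whose third component vanishes on $\overline\D$ and is positive elsewhere. The drop is \emph{smooth} if $\F$ can be taken in $C^\infty(\overline\B)$. Its free surface is $\Gamma=\F(\Sp)$, its wetted region is $\Sigma=\F(\D)$, and its contact line is $\mathcal C=\F(\p\D)$. We write $n$ for the outward unit normal on $\Gamma$ and $H=\diverge_\Gamma n$ for the mean curvature. Near $\mathcal C$ we have
\[
n=(\nu\sin\theta,\cos\theta),\qquad \theta\in(0,\pi),\quad \nu\in\R^2,\quad|\nu|=1 .
\]
Thus $\theta$ is the local inclination of the surface and $\nu$ is the outward normal of its horizontal sections.

We normalize the viscosity and the surface tension to be $1$. In a frame moving with the drop at the unknown velocity $\gamma\in\R^2$, the equations are
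\begin{equation}\label{NS}
\begin{cases}
\rho\,u\cdot\nabla u+\diverge S(p,u)=0,\quad \diverge u=0&\text{in }\Omega,\\
u\cdot n=0,\quad S(p,u)n=(H-\f\cdot x)n&\text{on }\Gamma,\\
u_3=0,\quad \alpha\p_3u'=u'+\gamma&\text{on }\Sigma,\\
\theta=\theta_m&\text{on }\mathcal C,\\
|\Omega|=V.
\end{cases}
\end{equation}
Here $S(p,u)=pI-\mathbb Du$ with $\mathbb Du=\nabla u+(\nabla u)^T$, and a prime on a vector denotes its horizontal part. The data are the density $\rho\ge0$, the volume $V>0$, the microscopic angle $\theta_m\in(0,\pi)$, the slip length $\alpha>0$, and the gravitational force density $\f\in\R^3$. The physical pressure is $p+\f\cdot x$, and the plane is tilted when $\f'\neq0$.

A \emph{strong solution} of \eqref{NS} consists of a drop with $\Gamma$ locally of class $H^{5/2}$, a vector $\gamma$, and functions
\[
u\in H^1(\Omega)\cap C(\overline\Omega)\cap H^2_{\rm loc}(\overline\Omega\setminus\mathcal C),\qquad p\in L^2(\Omega)\cap H^1_{\rm loc}(\overline\Omega\setminus\mathcal C)
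\]
that satisfy the equations almost everywhere and the angle condition at every point of $\mathcal C$.

The expected limit of \eqref{NS} involves Cox's function
\begin{equation}\label{G}
G(\theta)=\int_0^\theta\frac{t-\sin t\cos t}{2\sin t}\,dt ,
\end{equation}
which behaves like $\theta^3/9$ near zero. A \emph{quasi-static drop} is a triple $(\Omega,P,c)$, with $\Omega$ a smooth drop, $P\in\R$ and $c\in\R^2$, such that
\begin{equation}\label{QS}
H=P+\f\cdot x\ \text{ on }\Gamma,\qquad G(\theta)=G(\theta_m)+c\cdot\nu\ \text{ on }\mathcal C,\qquad|\Omega|=V .
\end{equation}
Horizontal translations, with the matching change of $P$, preserve \eqref{QS}. We call a quasi-static drop \emph{nondegenerate} if they generate all smooth solutions of the linearization of \eqref{QS} with respect to $(\Omega,P,c)$.

\subsection{Previous work}

The Stokes flow in a wedge with a sliding wall was computed by Moffatt \cite{Moffatt} and Huh-Scriven \cite{HS}. Voinov \cite{Voinov}, Hocking-Rivers \cite{HR} and Cox \cite{Cox} derived the relation between the speed and the apparent angle by formal asymptotics. Models like \eqref{QS}, in which a static surface is coupled to a law for the contact line, were used for sliding drops by Dussan-Chow \cite{DC} and Ben Amar-Cummings-Pomeau \cite{BCP}. Small slope versions were analyzed by Kim-Mellet \cite{KM} and Guidotti-Walker \cite{GW}. The experiments of Rio et al. \cite{Rio} indicate that the apparent angle of a sliding drop is indeed a function of the local normal velocity.

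Rigorous results on the logarithmic law are available for the thin-film equation. Giacomelli-Gnann-Otto \cite{GGO} and Gnann-Wisse \cite{GnW} treated one-dimensional traveling waves, and these papers are the closest in aim to ours. Giacomelli-Otto \cite{GO} and Delgadino-Mellet \cite{DM} studied spreading droplets.

For the Navier-Stokes system, steady planar flows with moving contact points were constructed by Kr\"oner \cite{Kroner} and Socolowsky \cite{Soc}, and without slip at the angle $\pi$ by Solonnikov \cite{Sol}. Jin \cite{Jin} treated a steady three-dimensional problem with the angle $\pi/2$. At fixed slip length, Guo-Tice \cite{GuoT} and Tice-Wu \cite{TW} proved the stability of planar equilibria, and Guo-Tice-Yang \cite{GTY} recently treated three dimensions. Bravin et al. \cite{Bravin} and Gnann et al. \cite{GKLMS} developed a well-posedness theory for planar Stokes flow in a wedge with Navier slip. We know of no earlier construction of a sliding drop for \eqref{NS}, and of no earlier proof of the Cox-Voinov law along a curved contact line for the free boundary Stokes or Navier-Stokes system.

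For viscous traveling waves without contact lines we refer, besides \cite{LT,KT}, to Koganemaru-Tice \cite{KT1}, Stevenson-Tice \cite{ST}, Banihashemi-Nguyen \cite{BN} and Abraham-Wheeler \cite{AW}.

\subsection{Reformulation in a fixed domain}\label{sec:flat}

Fix a quasi-static drop $(\Omega_0,P_0,c_0)$ with $\Omega_0=\F_0(\B)$. On $\B$ let $s\in\T=\R/2\pi\mathbb Z$ be the azimuthal angle, and put
\[
\xi=(1-|y|^2)/2,\qquad z=y_3,\qquad r=\xi+z .
\]
Then $r$ is comparable to the distance from the edge $\p\D$. On $\{r<1/2\}$ the coordinates $(s,\xi,z)$ preserve volume and orientation, and $\B,\Sp,\D$ become $\{\xi,z>0\}$, $\{\xi=0\}$, $\{z=0\}$. Near the edge we write vector fields on $\B$ and gradients in these coordinates.

Near the edge $\F_0\cdot e_3=ze^{k}$ with $k$ smooth. If a cutoff $\psi(r)$ equals $1$ near $0$, has small support, and has $r\psi'$ small, then $(s,\xi,z)\mapsto(s,\xi,ze^{\psi k})$ is a diffeomorphism of $\overline\B$. After composing with its inverse we may assume that $\F_0\cdot e_3=z$ for $r\le4r_0$, for some $r_0\le1/32$.

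Choose a smooth $\m:\overline\B\to\R^3$ with $\m\cdot n<0$ on $\overline\Sp$, $\m\cdot e_3=0$ on $\D$, and $\m=\p_\xi\F_0$ for $r\le4r_0$. Given a function $\eta$ on $\Sp$ we set
\begin{equation}\label{flat}
\F=\F_0+\m\,\E\eta,\qquad J=\det\nabla\F,\qquad K=J^{-1}\nabla\F,\qquad J_0=|\p_{y_1}\F\times\p_{y_2}\F|,
\end{equation}
where $\E$ is the extension operator of Lemma \ref{calc}. Note that $\F\cdot e_3=z$ for $r\le4r_0$.

We introduce the small parameter and the new unknowns
\[
\delta=\frac1{\log(r_0/\alpha)},\qquad\gamma=\delta c,\qquad u\circ\F=\delta Kw,\qquad p\circ\F=P+\delta q .
\]
The passage from $u$ to $w$ is the Piola transform, which preserves incompressibility and tangency to the boundary. Let $\Ht$ be the space of $H^1$ vector fields on $\B$ tangent to $\p\B$, and define
\[
\mathbb D_\eta w=2\sym\big(\nabla(Kw)(\nabla\F)^{-1}\big),\qquad
\mathfrak a_\eta(w,\phi)=\frac12\int_\B J\,\mathbb D_\eta w:\mathbb D_\eta\phi+\frac1\alpha\int_\D J_0\,Kw\cdot K\phi .
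\]
Then \eqref{NS} splits in two. The flow problem asks for $w\in\Ht$ and $q$ such that $\diverge w=0$ and
\begin{equation}\label{flow}
\mathfrak a_\eta(w,\phi)-\int_\B q\diverge\phi+\frac1\alpha\int_\D J_0\,c\cdot K\phi+\rho\delta\int_\B (w\cdot\nabla)(Kw)\cdot K\phi=0\quad\text{for all }\phi\in\Ht .
\end{equation}
The surface problem consists of the angle condition, the volume condition, and
\begin{equation}\label{surf}
H-P-\f\cdot x=\delta N\ \text{ on }\Sp,\qquad N=q-n\cdot(\mathbb D_\eta w)n ,
\end{equation}
where $x=\F|_\Sp$ and geometric quantities are viewed as functions on $\Sp$.

\subsection{Main results and discussion}

Our first result constructs sliding drops and identifies their limit.

\begin{thm}[Proved in Section \ref{sec:main}]\label{main}
Let $\rho\ge0$, $V>0$, $\theta_m\in(0,\pi)$ and $\f\in\R^3$, and suppose that $(\Omega_0,P_0,c_0)$ is a nondegenerate quasi-static drop. Then there are $\alpha_0,z_0,C>0$ such that for each $\alpha\in(0,\alpha_0)$ the system \eqref{NS} has a strong solution $(\Omega_\alpha,\gamma_\alpha,u_\alpha,p_\alpha)$ for which the following hold, with $\ell=\log(1/\alpha)$.
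\begin{enumerate}
\item The velocity of the drop satisfies $|\gamma_\alpha-c_0/\ell|\le C/\ell^2$.
\item We have $\Omega_\alpha=\F_\alpha(\B)$, where
\[
|\F_\alpha-\F_0|+|\p_s(\F_\alpha-\F_0)|\le C/\ell,\qquad|\nabla(\F_\alpha-\F_0)|\le C(1+|\log r|)/\ell .
\]
In particular, the contact lines converge in $C^1$.
\item We have $\norm{u_\alpha}_{L^\infty}+\norm{\nabla u_\alpha}_{L^2}^2+\norm{p_\alpha-P_0}_{L^2}^2\le C/\ell$.
\item The Cox-Voinov law holds: at every $x\in\overline{\Gamma_\alpha}$ with $x_3\le z_0$,
\begin{equation}\label{CV}
\Big|G(\theta(x))-G(\theta_m)-\gamma_\alpha\cdot\nu(x)\log\Big(1+\frac{x_3}\alpha\Big)\Big|\le C\Big(\frac1\ell+x_3\Big).
\end{equation}
\end{enumerate}
\end{thm}

At the height $x_3=\alpha^t$ with $0<t\le1$, \eqref{CV} says that $G(\theta)\to G(\theta_m)+(1-t)c_0\cdot\nu$. Thus the flow disappears in the no-slip limit but leaves a finite change in the contact angle. The theorem requires no symmetry, and no smallness of $\rho$, $\f$, $c_0$ or the angles.

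Our second result supplies nondegenerate quasi-static drops.

\begin{thm}[Proved in Section \ref{sec:tilt}]\label{tilt}
Let $V>0$, $\theta_m\in(0,\pi)$ and $\g\ge0$, and let $R_0$ be the base radius of the axisymmetric sessile drop with these parameters and $\f=-\g e_3$. Then there is $\ve>0$ such that the following hold whenever $|\f+\g e_3|<\ve$.
\begin{enumerate}
\item There is a nondegenerate quasi-static drop $(\Omega_0,P_0,c_0)$. Hence the conclusions of Theorem \ref{main} hold for every $\rho\ge0$.
\item If $\f'\ne0$ then $c_0\neq0$, and
\begin{equation}\label{mobility}
c_0=\frac{\theta_m-\sin\theta_m\cos\theta_m}{2\pi R_0\sin^2\theta_m}\,V\f'+O(|\f+\g e_3|^2).
\end{equation}
\end{enumerate}
\end{thm}

The case $\g>0$ covers drops of any size on a slightly tilted plane. The case $\g=0$ covers small Bond numbers at any inclination, including vertical walls. Some restriction on the data is to be expected, since fast drops are observed to form a corner at the rear \cite{PFL}. We do not address stability or global uniqueness.

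We now describe the proof. The viscous term $\delta N$ in \eqref{surf} is of size $\delta/r$ on $\alpha<r<r_0$. It is small on each dyadic scale, but there are about $1/\delta$ scales, so it cannot be treated as a perturbation. We show that $N$ equals the stress of the wedge flow determined by the local tangent plane, up to a remainder that is \emph{summable} over the scales, uniformly in $\alpha$. This reduces \eqref{surf} to a small perturbation of a prescribed mean curvature equation, in the spirit of Snoeijer's planar model \cite{Sno}.

Three difficulties are specific to three dimensions. First, $N$ depends on the direction of the unknown contact line, so the estimates must not lose derivatives along it. We measure this regularity in a Besov norm with summability index one, for which $L^1$ maximal regularity holds, as in Da Prato-Grisvard \cite{DPG}. Second, the fluid moves along the contact line, so Hardy's inequality fails for $r<\alpha$. There we use Widman's hole-filling \cite{Widman} instead. Third, the linearized curvature equation has singular coefficients that are not small. We remove them by taking the left side of the Cox-Voinov law as an unknown.

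The dyadic norms are modeled on the theory of elliptic problems in domains with edges \cite{MR}. From \cite{KT} we take the ideas of using only tangential derivatives near the wall, so that the friction term keeps its sign, and of running the inverse function theorem with constants uniform in $\alpha$.

\subsection{Notational conventions and outline of the article}

We identify $\R^2$ with $\R^2\times\{0\}$. The constants in $\lesssim$ and $O(\cdot)$ may depend on $\rho$ and the quasi-static drop but never on $\alpha$, which is always assumed small. An $\alpha$-dependent map between Banach spaces is \emph{uniformly smooth} if it is $C^2$ and its derivatives of order at most two are bounded independently of $\alpha$. We fix a smooth nonincreasing $\chi_0$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put
\[
\chi(r)=\chi_0(r/r_0)-\chi_0(r/\alpha),\qquad\text{so that}\qquad\delta\int_0^\infty\chi(r)\frac{dr}r=1 .
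\]
Section \ref{sec:approx} introduces the spaces and an approximate free surface. Sections \ref{sec:stokes} and \ref{sec:lin} contain the linear theory of the flow and of the surface. Section \ref{sec:nonlin} proves the theorems, and the appendix collects analytic tools.

\section{Function spaces and the approximate free surface}\label{sec:approx}

\subsection{Function spaces}

Let $T_\sigma$ denote rotation by the angle $\sigma$ about the $y_3$-axis. Given a rotation invariant norm, we define
\[
\norm f^\sharp=\norm f+\int_0^1\sigma^{-7/4}\norm{T_\sigma f-f}\,d\sigma ,
\]
and we mark the corresponding space with a subscript $\sharp$. This adds $3/4$ of a derivative in $s$. As usual $\norm f^\sharp\asymp\sum_{k\ge0}2^{3k/4}\norm{\Delta_kf}$, where the $\Delta_k$ are smooth Littlewood-Paley projections in $s$. Rotating tensors geometrically or componentwise gives equivalent norms.

A bounded linear map $L$ with
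\begin{equation}\label{comm}
\norm{T_\sigma L-LT_\sigma}\lesssim\sigma
\end{equation}
is clearly also bounded between the $\sharp$ spaces. If $\norm{L^{-1}}\lesssim1$, then $L^{-1}$ satisfies \eqref{comm} as well, because $T_\sigma L^{-1}-L^{-1}T_\sigma=L^{-1}(LT_\sigma-T_\sigma L)L^{-1}$.

\begin{defn}
Let $A_0=\B\cap\{r>1/8\}$ and $A_j=\B\cap\{2^{-j-3}<r<2^{-j-1}\}$ for $j\ge1$, and define $\Sp_j\subset\Sp$ by the same inequalities. Set
\[
\norm f_{m,j}^2=\sum_{l\le m}4^{-jl}\norm{\nabla^lf}_{L^2(A_j)}^2,\qquad|f|_{0,j}=2^{-j/2}\norm f_{L^2(\Sp_j)},\qquad|f|_{1/2,j}=\inf_{\tilde f|_{\Sp_j}=f}\norm{\tilde f}_{1,j}.
\]
Let $\omega_j=(1+2^j\alpha)^\mu$, where $\mu\in(0,1/4]$ will be fixed in Theorem \ref{stokes}. For $m=0,1,2$ and $t=0,1/2$ we define spaces by the norms
\[
\norm f_{W^m}=\sum_j\omega_j\norm f_{m,j},\qquad\norm f_{Y^t}=\sum_j\omega_j|f|_{t,j},\qquad\norm f_\M=\sup_j2^j\norm f_{2,j}^\sharp .
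\]
For $l=1,2$ let $X^l$ consist of the functions on $\Sp$ whose derivatives of order at most $l$ lie in $Y^{1/2}_\sharp$. Finally, $Z$ is the space of restrictions to $\{z=0\}$ of elements of $X^1$, with the quotient norm.
\end{defn}

The norm $|\cdot|_{1/2,j}$ is a rescaled $H^{1/2}$ norm. Each of the local norms of $1/r$ is of order one. Thus $W^m$ and $Y^t$ contain functions that are summably smaller than $1/r$, with some extra decay below the slip length, while $\M$ contains functions of order one.

\begin{lem}[Proved in Section \ref{sec:calc}]\label{calc}
The following hold uniformly in $\alpha$, and also with all $\omega_j$ replaced by $1$.
\begin{enumerate}
\item $\M\subset L^\infty$ is a Banach algebra that contains $C^\infty(\overline\B)$, $z/r$, $r/(r+\alpha)$ and $\chi$. It acts boundedly by multiplication on $W^m_\sharp$ and $Y^{1/2}_\sharp$. Moreover,
\[
\norm{rfg}_{W^0_\sharp}\lesssim\norm f_{W^1_\sharp}\norm g_{W^1_\sharp},\qquad\norm f_{W^2_\sharp}+\norm{r\nabla f}_{W^1_\sharp}\lesssim\norm f_\M .
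\]
\item If $\Psi\in C^\infty(\R^d)$, then $f\mapsto\Psi(f)$ is uniformly smooth from bounded subsets of $\M^d$ to $\M$.
\item If $f,\nabla f\in W^1_\sharp$, then $\norm f_\M\lesssim\norm{(f,\nabla f)}_{W^1_\sharp}$. Also $f$ is continuous on $\overline\B$ and $C^{1/4}$ in $s$.
\item For each $\ve_1\in(0,1/2)$ there is a linear extension operator $\E$ from $\Sp$ to $\B$, commuting with rotations, such that $\sum_{i\le l}\norm{\nabla^i\E\eta}_{W^1_\sharp}\lesssim\norm\eta_{X^l}$ for $l=1,2$. If $\eta$ is supported in $\{z\le2r_0\}$, then $\E\eta=\chi_0(r/4r_0)\E_0\eta$, where
\begin{equation}\label{E0}
\E_0\eta(s,\xi,z)=\iint\varphi(a,b)\,\eta(s+\ve_1\xi a,\,z+\ve_1\xi b)\,da\,db
\end{equation}
and $0\le\varphi\in C_c^\infty((0,1)\times(1,2))$ has integral one.
\end{enumerate}
\end{lem}

In particular, the elements of $X^1$ are traces of elements of $\M$ and are continuous on $\overline\Sp$, and $X^1$ is an algebra.

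\subsection{The model equation}

Define $\lambda(z)=\delta\int_0^z\chi(t)\,dt/t$. Then $\lambda=0$ for $z\le\alpha$ and $\lambda=1$ for $z\ge2r_0$, and on $(0,1]$
\begin{equation}\label{lam}
0\le1-\lambda\lesssim\delta(1+|\log z|),\qquad|\lambda^{(l)}|\lesssim\delta(z+\alpha)^{-l}\ \ (l\ge1),\qquad\lambda=\delta\log(1+z/\alpha)+O(\delta).
\end{equation}
Let $\chi_1(z)$ be a cutoff equal to $1$ for $z\le3r_0$ and to $0$ for $z\ge4r_0$, and put $\varkappa=\chi_1G'(\theta)/\sin\theta+1-\chi_1>0$. The model operator is
\begin{equation}\label{Xi}
\Xi_\alpha(\eta,P,c)=\Big(\varkappa(H-P-\f\cdot x)+\lambda'\,c\cdot\nu,\ \ \big(G(\theta)-\lambda\,c\cdot\nu\big)\big|_{z=0}-G(\theta_m),\ \ \int_\Omega(1,x')-\int_{\Omega_0}(1,x')\Big).
\end{equation}
Its last component fixes the volume and the horizontal position. Since $\lambda(0)=0$, its second component vanishes exactly when $\theta=\theta_m$ on $\mathcal C$.

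We write $\Xi_0$ for the same expression with $\lambda\equiv1$. Then $\Xi_0(0,P_0,c_0)=0$ by \eqref{QS}. Tangential variations of a solution do not affect the linearized equations, so nondegeneracy means that $D\Xi_0(0,P_0,c_0)$ has no nonzero smooth element in its kernel.

We next rewrite $\Xi_\alpha$ for $z\le3r_0$. There $x_3=z$, so $\p_sx$ is horizontal, $\nu$ is its unit normal, and $\cot\theta=-\nu\cdot\p_zx$. The unit vector of steepest ascent is
\[
(-\nu\cos\theta,\sin\theta)=\sin\theta\,(\p_zx-\beta\p_sx),\qquad\beta=\p_zx\cdot\p_sx/|\p_sx|^2 .
\]
Computing $\diverge_\Gamma n$ in the frame formed by this vector and $\p_sx/|\p_sx|$ gives
\[
H=\sin\theta\,(\kappa_0+\beta\p_s\theta-\p_z\theta),\qquad\kappa_0=\p_s\nu\cdot\p_sx/|\p_sx|^2 .
\]
Therefore the first two components of $\Xi_\alpha$ are
\begin{equation}\label{Qform}
-\p_zQ+\Theta\qquad\text{and}\qquad Q|_{z=0}-G(\theta_m),
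\end{equation}
where
\[
Q=G(\theta)-\lambda\,c\cdot\nu,\qquad\Theta=G'(\theta)\Big(\kappa_0+\beta\p_s\theta-\frac{P+\f\cdot x}{\sin\theta}\Big)-\lambda\,c\cdot\p_z\nu .
\]
Here $Q$ is a smooth function of $(s,z,\eta,\nabla\eta,c,\lambda)$, and $\Theta$ is a smooth function of these variables, $P$ and $\p_s\nabla\eta$. Neither contains $\lambda'$ or $\p_z^2\eta$.

To build an approximate solution, let $\nu_0(s)$ be the normal of the contact line of $\Omega_0$. For $t\in[0,1]$ define $\theta(s,t)$ and $h(s,t)$ by
\[
G(\theta(s,t))=G(\theta_m)+t\,c_0\cdot\nu_0(s),\qquad h(s,t)=\frac{\cot\theta(s,1)-\cot\theta(s,t)}{\nu_0(s)\cdot\m(s,0,0)} .
\]
The angle $\theta(s,t)$ lies between $\theta_m$ and the contact angle $\theta(s,1)$ of $\Omega_0$, so $h$ is smooth. It is the value of $\p_z\eta$ that produces the angle $\theta(s,t)$ when $z=\eta=\p_s\eta=0$. We set
\[
\eta_*(s,z)=-\int_z^1h(s,\lambda(z'))\,dz'.
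\]
This function is smooth on $\overline\Sp$ and vanishes for $z\ge2r_0$. Since $h(s,1)=0$, \eqref{lam} gives, for $k\ge0$ and $l\ge1$,
\begin{equation}\label{etastar}
|\p_s^k\eta_*|\lesssim\delta,\qquad|\p_s^k\p_z\eta_*|\lesssim1-\lambda,\qquad|\p_s^k\p_z^{l+1}\eta_*|\lesssim\delta(z+\alpha)^{-l}.
\end{equation}
We fix $\ve_1$ in \eqref{E0} so small that $|\p_\xi\E_0\eta_*|\le1/2$, and we write $\F_*$ for the map \eqref{flat} with $\eta=\eta_*$.

\begin{lem}\label{approx}
There is a ball $\mathcal O\subset X^2\times\R\times\R^2$ about $(\eta_*,P_0,c_0)$, with radius independent of $\alpha$, such that the following hold.
\begin{enumerate}
\item We have $\norm{\eta_*}_{X^2}\lesssim1$. The map $\F_*$ obeys the bounds in the second item of Theorem \ref{main}, and
\begin{equation}\label{symbol}
|\nabla^l\p_s^k\nabla\F_*|\lesssim(r+\alpha)^{-l}\qquad(k,l\ge0).
\end{equation}
\item On $\mathcal O$ the maps $\F$ are uniformly bi-Lipschitz and define drops, and $\Xi_\alpha:\mathcal O\to Y^{1/2}_\sharp\times Z\times\R^3$ is uniformly smooth.
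\item We have $\norm{\Xi_\alpha(\eta_*,P_0,c_0)}\lesssim\delta$. At $(\eta_*,c_0)$ we also have $|Q-G(\theta_m)|\lesssim\delta+z$ for $z\le3r_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Since there are $O(1/\delta)$ indices with $2^{-j}\ge\alpha$, we have
\begin{equation}\label{sums}
\sum_j\omega_j2^{-j}\Big(1+j+\frac\delta{2^{-j}+\alpha}\Big)\lesssim1 .
\end{equation}
Together with \eqref{lam} and \eqref{etastar} this yields
\begin{equation}\label{sizes}
\norm{\eta_*}_{X^2}+\norm{\p_s\eta_*}_{X^2}+\norm\lambda_{X^1}\lesssim1,\qquad\norm{(\eta_*,\p_s\eta_*,z(1-\lambda))}_{X^1}+\norm{1-\lambda}_{Y^{1/2}_\sharp}\lesssim\delta .
\end{equation}
The pointwise bounds in the first item follow from \eqref{etastar}, because $z+\ve_1\xi b\asymp r$ in \eqref{E0}.

For $r\ge r_0$ we have $\nabla\F_*=\nabla\F_0+O(\delta)$, and for $r\le4r_0$ we have
\[
\nabla\F_*=\nabla\F_0\,(I+e_\xi\otimes\nabla\E\eta_*)+O(\delta).
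\]
The matrices $I+e_\xi\otimes b$ with $|b|\le C$ and $|b\cdot e_\xi|\le1/2$ form a convex set of uniformly invertible matrices. Integrating along segments shows that $\F_*$ is uniformly bi-Lipschitz on coordinate cubes of a small fixed size. Points that are farther apart stay apart because $|\F_*-\F_0|\lesssim\delta$. By Lemma \ref{calc} this persists on a small ball $\mathcal O$, and $\F\in C^1(\overline\B)$. Also $\F\cdot e_3\asymp y_3$, since $|\m\cdot e_3|\lesssim y_3$ and $\E\eta$ is small. Finally, $H$ is affine in $\nabla^2\eta$ with coefficients smooth in $(\eta,\nabla\eta)$, so uniform smoothness follows from Lemma \ref{calc} and \eqref{sizes}.

For the third item we compare \eqref{Qform} at $(\eta_*,\lambda)$ with its value at $(0,1)$, which is zero. The two agree for $z\ge2r_0$. By \eqref{sizes}, each argument of $\Theta$ is bounded in $X^1$ and changes by $O(\delta)$ in $Y^{1/2}_\sharp$. Hence so does $\Theta$.

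The change in $Q$ is a smooth function of $(s,z,\lambda,\eta_*,\p_s\eta_*)$, because $\p_z\eta_*=h(s,\lambda)$. By the definition of $h$, this function vanishes when its last two arguments vanish and either $z=0$ or $\lambda=1$. It therefore equals
\[
d_1\eta_*+d_2\p_s\eta_*+d_3z(1-\lambda),
\]
with $d_i$ smooth in the same variables, and this is $O(\delta)$ in $X^1$ by \eqref{sizes}. This bounds the first two components of $\Xi_\alpha$. It also gives the claim about $Q$, since $Q=G(\theta_m)+O(z)$ at $(0,1)$. The last component is $O(\delta)$ because $|\F_*-\F_0|\lesssim\delta$.
\end{proof}

\section{The Stokes equations with Navier conditions near an edge}\label{sec:stokes}

In this section we solve the linear flow problem in the approximate drop $\F_*(\B)$. Fix a rotation invariant $\psi_0\in C_c^\infty(\B\cap\{r>1/4\})$ with integral one.

\begin{defn}
Let $\mathsf U$ be the space of $(w,q)\in\Ht\times L^2$ with $\int\psi_0q=0$ and finite norm
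\[
\norm{\nabla w}_{W^1}+\norm{w/(r+\alpha)}_{W^2}+\norm q_{W^1}.
\]
Let $\mathsf F$ be the space of pairs $(\Lambda,g)$, where $\int_\B g=0$ and $\Lambda$ is a functional on $\Ht$ of the form
\begin{equation}\label{data}
\Lambda(\phi)=\int_\B(F:\nabla\phi+f\cdot\phi)+\frac1\alpha\int_\D k\cdot\phi .
\end{equation}
Its norm is the infimum of $\norm F_{W^1}+\norm{rf}_{W^0}+\norm{k/(r+\alpha)}_{W^2}+\norm g_{W^1}$ over such representations. We define
\[
L_\eta(w,q)=\Big(\phi\mapsto\mathfrak a_\eta(w,\phi)-\int_\B q\diverge\phi,\ \ \diverge w\Big).
\]
\end{defn}

The integral of $f\cdot\phi$ converges, since $\omega_j$ eventually grows geometrically and $2^j\norm\phi_{0,j}\lesssim(1+j)\norm\phi_{H^1}$ by \eqref{tele}. We write $L_*$ and $\mathfrak a_*$ when $\eta=\eta_*$. For $O\subseteq\B$ we use the energy norm
\[
\en w_O^2=\int_O\Big(|\nabla w|^2+\frac{|w|^2}{(r+\alpha)^2}\Big)+\frac1\alpha\int_{\D\cap\p O}|w|^2,
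\]
omitting the subscript when $O=\B$.

\begin{lem}\label{weak}
We have $\mathfrak a_*(w,w)\asymp\en w^2$. For each bounded functional $\Lambda$ on $\Ht$ and each $g\in L^2$ of mean zero, the equation $L_*(w,q)=(\Lambda,g)$ has a unique solution in $\Ht\times L^2$ with $\int\psi_0q=0$, and
\begin{equation}\label{energy}
\en w+\norm q_{L^2}\lesssim\sup_{\en\phi\le1}|\Lambda(\phi)|+\norm g_{L^2}.
\end{equation}
\end{lem}

\begin{proof}
Poincar\'e's inequality gives $4^j\int_{A_j}|w|^2\lesssim\int_{A_j}|\nabla w|^2+2^j\int_{\D\cap\p A_j}|w|^2$. Multiplying by $(1+2^j\alpha)^{-2}$ and summing, we obtain the Hardy inequality
\begin{equation}\label{hardy}
\en w^2\lesssim\norm{\nabla w}_{L^2}^2+\alpha^{-1}\norm w_{L^2(\D)}^2\qquad\text{for all }w\in H^1(\B).
\end{equation}
By \eqref{symbol}, $\en{Kw}\asymp\en w$. Korn's inequality (Section \ref{sec:quoted}) shows that $(Kw)\circ\F_*^{-1}$ is within $C\norm{\mathbb D_{\eta_*}w}_{L^2}$ of a rigid motion in $H^1$. A rigid motion is controlled by its trace on the wetted region. With \eqref{hardy} this proves the first claim.

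The divergence has a bounded right inverse from mean zero $L^2$ functions to $H^1_0(\B)$, and $\en\phi\lesssim\norm{\nabla\phi}_{L^2}$ on $H^1_0$ by \eqref{hardy}. We use it to remove $g$, solve for $w$ by the Lax-Milgram theorem, and use it again to recover and estimate $q$.
\end{proof}

\begin{thm}\label{stokes}
There is $\mu\in(0,1/4]$, independent of $\alpha$, such that $L_*:\mathsf U\to\mathsf F$ and $L_*:\mathsf U_\sharp\to\mathsf F_\sharp$ are isomorphisms with uniformly bounded inverses.
\end{thm}

\begin{proof}
By \eqref{symbol}, $L_*:\mathsf U\to\mathsf F$ is uniformly bounded and satisfies \eqref{comm}. So it suffices to bound the solution from Lemma \ref{weak} in $\mathsf U$, for data of norm at most one in $\mathsf F$. Let $j_\alpha=\lceil\log_2(1/\alpha)\rceil$.

\textbf{Step 1:} Reduction of the data. The cutoff $\psi=\chi_0(4z/r)$ equals $1$ on $\D$ and $0$ on $\Sp$. Let $\tilde k$ be the horizontal field with $J_0K\tilde k\cdot K\phi=k\cdot\phi$ for all horizontal $\phi$. The pair $(\psi(1-\chi_0(r/\alpha))\tilde k,0)$ is bounded in $\mathsf U$. Subtracting it from $(w,q)$ changes $F,f,g$ by bounded amounts and leaves the boundary term
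\[
\frac1\alpha\int_\D\chi_0(r/\alpha)k\cdot\phi=-\frac1\alpha\int_\B\p_{y_3}\big(\psi\chi_0(r/\alpha)k\cdot\phi\big).
\]
Since $r+\alpha\asymp\alpha$ on its support, this term can be included in $F$ and $f$. We may thus assume $k=0$.

For Steps 2 and 3 we also rewrite $f$. Let $\bar f(s,\xi,z)=\int_0^1tf(s,t\xi,tz)\,dt$. Integration along rays gives
\[
\int_\B\chi_0(r/\alpha)f\cdot\phi=-\int_\B\bar f\cdot(\xi\p_\xi+z\p_z)\big(\chi_0(r/\alpha)\phi\big),
\]
first for smooth $\phi$ and then by density. By Minkowski's inequality, $\norm{r\bar f}_{0,j}\lesssim\sum_{i\ge j-1}\norm{rf}_{0,i}$. The weights $\omega_j$ grow geometrically for $j\ge j_\alpha$, so we obtain a representation of $\Lambda$ for which
\begin{equation}\label{dsum}
\sum_j\omega_j\,\mathfrak d(A_j)\lesssim1,\qquad\text{where }\mathfrak d(O)^2=\int_O|F|^2+(r+\alpha)^2|f|^2+|g|^2 .
\end{equation}
We also write $\mathfrak e(O)^2=\en w_O^2+\norm q_{L^2(O)}^2$ and $U_j=\B\cap\{r<2^{-j}\}$.

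\textbf{Step 2:} Scales above the slip length. Let $t$ be $\log_2(1/r)$ truncated to $[2,j_\alpha]$. For $0\le i\le j_\alpha$ put $\varpi=2^{-\ve|t-i|}$, so that $|\nabla\varpi|\lesssim\ve\varpi/(r+\alpha)$ and $\int\psi_0\varpi q=0$. Testing the equation with $\varpi\phi$ shows that
\[
L_*(\varpi w,\varpi q)=(\Lambda(\varpi\,\cdot),\varpi g)+\text{terms containing }\nabla\varpi .
\]
The friction term contributes nothing to the latter terms, and their norm on the right of \eqref{energy} is at most $C\ve(\en{\varpi w}+\norm{\varpi q}_{L^2})$. For small fixed $\ve$ we absorb them and get
\[
\mathfrak e(A_i)\lesssim\sum_j2^{-\ve|\min(j,j_\alpha)-i|}\,\mathfrak d(A_j).
\]
When $i=j_\alpha$ the right side also bounds $\mathfrak e(U_{j_\alpha})$. Summing over $i$ gives
\begin{equation}\label{outer}
\mathfrak e(U_{j_\alpha})+\sum_{i\le j_\alpha}\mathfrak e(A_i)\lesssim1 .
\end{equation}

\textbf{Step 3:} Scales below the slip length. Let $j\ge j_\alpha$, $O=U_j\setminus U_{j+1}$ and $b=\mathfrak e(O)+\mathfrak d(U_j)$. Let $m(s)$ be the mean of the $s$-component of $w$ over the cross-section of $O$, and put $\bar w=m(s)\p_s$. This field is tangent to both faces. The other two components of $w$ each vanish on one face, so Poincar\'e's inequality on cross-sections gives
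\[
2^j\norm{w-\bar w}_{L^2(O)}+\norm{\nabla\bar w}_{L^2(U_j)}\lesssim\norm{\nabla w}_{L^2(O)},\qquad\norm m_{L^2(\T)}^2\lesssim\norm{\nabla w}_{L^2(O)}^2+2^j\norm w^2_{L^2(\D\cap\p O)} .
\]
Since $2^{-j}\le\alpha$, it follows that $\en{\bar w}_{U_j}\lesssim\en w_O$.

The field $\phi=\chi_0(2^{j+1}r)(w-\bar w)\in\Ht$ is therefore supported in $\overline{U_j}$ and satisfies $\en{w-\phi}_{U_j}\lesssim b$. In particular, $\norm{\diverge\phi}_{L^2}\lesssim b$. Testing with $\phi$ and using coercivity, we find that
\[
\en\phi^2\lesssim b\,\big(\en\phi+\norm q_{L^2(U_j)}\big).
\]
To estimate the pressure, cut $U_j$ along $s$ into prisms of length comparable to $2^{-j}$. On each prism, a right inverse of the divergence bounds $q$ minus its mean by the local norms of $w$ and of the data. The mean is then controlled through the part of the prism that lies in $O$. Summing squares gives $\norm q_{L^2(U_j)}\lesssim\en w_{U_j}+b\lesssim\en\phi+b$.

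Hence $\mathfrak e(U_j)\lesssim b$, which implies
\[
\mathfrak e(U_{j+1})^2\le C\big(\mathfrak e(U_j)^2-\mathfrak e(U_{j+1})^2\big)+C\mathfrak d(U_j)^2 .
\]
Thus $\mathfrak e(U_{j+1})\le\vartheta\,\mathfrak e(U_j)+\mathfrak d(U_j)$, with $\vartheta<1$ independent of $\alpha$ and $\mu$. We fix $\mu$ with $2^\mu\vartheta<1$. Iterating, and using \eqref{dsum} and \eqref{outer}, we conclude that
\begin{equation}\label{esum}
\sum_j\omega_j\,\mathfrak e(A_j)\lesssim1 .
\end{equation}

\textbf{Step 4:} Second derivatives. We return to the first representation in Step 1 and claim that
\begin{equation}\label{H2}
\norm{\nabla w}_{1,j}+\norm q_{1,j}\lesssim\sum_{|i-j|\le1}\big(\mathfrak e(A_i)+\norm F_{1,i}+\norm{rf}_{0,i}+\norm g_{1,i}\big).
\end{equation}
This is the usual difference quotient estimate \cite{SS}, and we check that it is uniform in $\alpha$. Cover $A_j$, with bounded overlap, by coordinate balls of radius comparable to $2^{-j}$. We arrange that each double ball $O$ meets at most one face, which is flat in volume preserving coordinates. Let $b$ be $2^j$ times the right side of \eqref{H2} with the norms restricted to $O$.

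By \eqref{symbol}, the terms of $\mathfrak a_*$ in which a derivative falls on $K$ can be included in $F$ and $f$. Let $\psi$ be a cutoff for the ball, $D$ a tangential difference quotient, and $D^*$ its adjoint. The field $D^*(\psi^2Dw)$ is admissible. When we test with it, the friction term contributes $\alpha^{-1}\int_\D J_0|K\psi Dw|^2$, which is part of $\mathfrak a_*(\psi Dw,\psi Dw)$, and a commutator bounded by $C2^j\en w_O\en{\psi Dw}$. The other commutators involve $w$ only through $\nabla w$ and $w/(r+\alpha)$. Therefore
\[
\en{\psi Dw}^2\lesssim b\,\big(b+\en{\psi Dw}+\norm{\psi Dq}_{L^2}\big).
\]
Next we test with $D^*(\psi\phi)$, where $\phi\in H_0^1(O\cap\B)$ has divergence equal to $\psi Dq$ minus its mean. This gives $\norm{\psi Dq}_{L^2}\lesssim\en{\psi Dw}+b$. So the tangential derivatives of $\nabla w$ and $q$ are bounded by $Cb$.

The remaining derivatives follow from the interior equations. The divergence constraint gives the second normal derivative of the normal component of $w$. The tangential momentum equations then give that of the other components, and the normal momentum equation gives the normal derivative of $q$. Summing squares over the balls proves \eqref{H2}, and with \eqref{esum} the theorem follows.
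\end{proof}

\section{Linear analysis of the free surface equation}\label{sec:lin}

We now study
\[
\Upsilon_\alpha=D\Xi_\alpha(\eta_*,P_0,c_0):X^2\times\R\times\R^2\to Y^{1/2}_\sharp\times Z\times\R^3 .
\]
The first estimate does not use nondegeneracy.

\begin{prop}\label{apriori}
For all $(\zeta,\dot P,\dot c)\in X^2\times\R\times\R^2$ we have
\begin{equation}\label{apri}
\norm\zeta_{X^2}\lesssim\norm{\Upsilon_\alpha(\zeta,\dot P,\dot c)}+\norm{(\zeta,\nabla\zeta)}_{Y^0_\sharp}+|\dot P|+|\dot c| .
\end{equation}
\end{prop}

\begin{proof}
Assume that the right side equals one. Let $g$ and $b$ be the first two components of $\Upsilon_\alpha(\zeta,\dot P,\dot c)$, with $b$ extended to an element of $X^1$ of norm at most $2$.

\textbf{Step 1:} A first order system. Linearizing \eqref{Qform} gives $\p_z\dot Q=\dot\Theta-g$ for $z\le3r_0$, and $\dot Q=b$ at $z=0$. Here
\begin{equation}\label{Qdot}
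\dot Q=a_2\p_z\zeta+a_1\p_s\zeta+a_0\zeta-\lambda\,\dot c\cdot\nu,\qquad a_2=G'(\theta)\sin^2\theta\ \nu\cdot\m\le-1/C,
\end{equation}
and $\dot\Theta$ is linear in $\p_s\nabla\zeta$, $\nabla\zeta$, $\zeta$, $\dot P$, $\dot c$. By \eqref{etastar}, all coefficients and all their $s$-derivatives are uniformly bounded.

Let $\chi_2(z)$ be a cutoff equal to $1$ for $z\le2r_0$ and supported in $z<3r_0$. Put $U=\chi_2\,(\p_s\zeta,\dot Q-b)$. Eliminating $\p_z\zeta$ with \eqref{Qdot}, we obtain
\begin{equation}\label{system}
\p_zU=M\p_sU+\Psi,\qquad U_2|_{z=0}=0,\qquad\norm{(U,\Psi)}_{Y^0_\sharp}\lesssim1 .
\end{equation}
The principal part of the linearized curvature equation is a nonzero multiple of $g^{il}\p_i\p_l\zeta$, where $(g^{il})$ is the inverse metric of the surface. Hence
\[
M=AM_0A^{-1},\qquad A=\begin{pmatrix}1&0\\a_1&a_2\end{pmatrix},\qquad M_0=\begin{pmatrix}0&1\\-g^{ss}/g^{zz}&-2g^{sz}/g^{zz}\end{pmatrix}.
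\]
The quadratic form $\det(v,M_0v)=-g^{il}v_iv_l/g^{zz}$ is negative definite and $\det A=a_2<0$. So
\begin{equation}\label{ell}
\det(v,Mv)\gtrsim|v|^2\qquad\text{for all }v\in\R^2 .
\end{equation}

\textbf{Step 2:} Frequency localization. For $k\ge1$ let $U^k=\Delta_kU$. It solves \eqref{system} with source $\Psi^k=\Delta_k\Psi+[\Delta_k,M]\p_sU$. Put
\[
y(z)=\norm{U^k}_{L^2(\T)},\qquad d(z)=\norm{\Psi^k}_{L^2(\T)}+y(z),\qquad I(z)=\int_\T U^k_2\,\mathcal HU^k_1\,ds,
\]
where $\mathcal H$ is the Hilbert transform, so that $\p_s=-|D_s|\mathcal H$. Then $|I|\le y^2$, $I(0)=0$, and $I'=\int_\T\det(\mathcal HU^k,\p_zU^k)$. The operator $|D_s|^{1/2}[|D_s|^{1/2},M]$ is bounded on $L^2(\T)$, so \eqref{ell} and the equation give
\[
-I'\ge C^{-1}2^ky^2-Cyd,\qquad|(y^2)'|\lesssim2^ky^2+yd .
\]
Fix $z'>0$ and let $\varpi(z)=\exp(-\ve2^k|z-z'|)$. We multiply the first inequality by $\varpi^2$ and integrate by parts. For small fixed $\ve$ this gives $2^k\int\varpi^2y^2\lesssim\int\varpi^2yd$. The second inequality then yields
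\[
\sup(\varpi y)^2\le\int|(\varpi^2y^2)'|\lesssim\sup(\varpi y)\int\varpi d,\qquad\text{so}\qquad y(z')\lesssim\int_0^\infty e^{-\ve2^k|z-z'|}d(z)\,dz .
\]
By Lemma \ref{conv}, $2^k\norm{U^k}_{Y^0}\lesssim\norm{(\Psi^k,U^k)}_{Y^0}$.

Since $M$ is smooth in $s$ uniformly in $z$, the operator $[\Delta_k,M]\p_s\Delta_l$ has norm $O(2^{-|k-l|})$ on $L^2(\T)$. Multiplying by $2^{3k/4}$ and summing, we obtain $\norm{\p_sU}_{Y^0_\sharp}\lesssim1$. Then \eqref{system} gives $\norm{\nabla U}_{Y^0_\sharp}\lesssim1$.

\textbf{Step 3:} Return to $\zeta$. We have
\[
2^j|f|_{1/2,j}\lesssim2^j|f|_{0,j}+|\nabla f|_{0,j}\lesssim\norm{(f,\nabla f)}_{Y^0},
\]
where the second bound follows by integrating $\p_zf$ in $z$. Suppose that $a$, $z\nabla a$ and their $s$-derivatives are $O(1+\delta/(z+\alpha))$. Then \eqref{sums} and \eqref{comm} show that
\begin{equation}\label{lot}
\norm{af}_{Y^{1/2}_\sharp}\lesssim\norm{(f,\nabla f)}_{Y^0_\sharp}.
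\end{equation}
By \eqref{etastar}, this applies to the gradients of the coefficients in \eqref{Qdot}. Solving \eqref{Qdot} for $\p_z\zeta$ and differentiating, we bound $\nabla^2\zeta$ in $Y^0_\sharp$ on $\{z\le2r_0\}$. On $\{z\ge r_0\}$ the coefficients are uniformly smooth, and the same bound follows from the interior $H^2$ estimate applied to $\zeta$ and to $T_\sigma\zeta-\zeta$.

Finally, write the equation as $a^{il}\p_i\p_l\zeta=g+(\text{lower order terms})$. The lower order coefficients are of the type allowed in \eqref{lot}, so the right side is bounded in $Y^{1/2}_\sharp$. After rescaling $\Sp_j$ by $2^j$, the $a^{il}$ are uniformly elliptic with bounded derivatives. The interior $H^{5/2}$ estimate on small balls, applied to $\zeta$ minus affine functions, gives
\[
|\nabla^2\zeta|_{1/2,j}\lesssim\sum_{|j'-j|\le1}\big(|a^{il}\p_i\p_l\zeta|_{1/2,j'}+|(\nabla\zeta,\nabla^2\zeta)|_{0,j'}\big).
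\]
We apply this to $\zeta$, and then to $T_\sigma\zeta-\zeta$, for which the commutator with $a^{il}$ is $O(\sigma)\norm{\nabla^2\zeta}_{Y^{1/2}}$. Summing in $j$ and integrating in $\sigma$ proves \eqref{apri}.
\end{proof}

\begin{thm}\label{iso}
If $(\Omega_0,P_0,c_0)$ is nondegenerate, then for small $\alpha$ the map $\Upsilon_\alpha$ is an isomorphism and $\norm{\Upsilon_\alpha^{-1}}\lesssim1$.
\end{thm}

\begin{proof}
We first show that $\Upsilon_\alpha$ is uniformly bounded below. If not, there are $\alpha_i\to0$ and triples $(\zeta_i,\dot P_i,\dot c_i)$ of norm one whose images tend to zero in norm. The $\zeta_i$ are uniformly Lipschitz and bounded in $H^{5/2}_{\rm loc}(\Sp)$. Along a subsequence, $(\dot P_i,\dot c_i)\to(\dot P,\dot c)$ and $\zeta_i\to\zeta$ in $C(\overline\Sp)\cap C^1_{\rm loc}(\Sp)\cap H^2_{\rm loc}(\Sp)$. By Fatou's lemma, $\zeta$ lies in the space $X^2$ with weights $\omega_j=1$. So Lemma \ref{calc} shows that $\zeta\in C^1(\overline\Sp)$, with boundary values in $C^{1,1/4}$.

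On compact subsets of $\Sp$ we have $\lambda\to1$ and $\eta_*\to0$ smoothly, and $\nabla\eta_*$ is bounded on all of $\Sp$. Hence the first and last components of $D\Xi_0(0,P_0,c_0)(\zeta,\dot P,\dot c)$ vanish.

For the boundary condition, note that $\dot\Theta_i(\cdot,z)$ is bounded in $H^{-1}(\T)$ uniformly in $z$, and that the $Y^0$ norm controls the $L^1_zL^2_s$ norm. Integrating $\p_z\dot Q_i=\dot\Theta_i-g_i$ from $0$ to $z$ gives
\[
\norm{\dot Q_i(\cdot,z)}_{H^{-1}(\T)}\le Cz+o(1).
\]
Let $i\to\infty$ with $z>0$ fixed, and then let $z\to0$. We find that the linearization of $G(\theta)-c\cdot\nu$ vanishes on the edge. Thus $(\zeta,\dot P,\dot c)$ is in the kernel of $D\Xi_0(0,P_0,c_0)$. By \eqref{Qdot} the boundary condition is oblique, so $\zeta$ is smooth (Section \ref{sec:quoted}). Nondegeneracy now gives $(\zeta,\dot P,\dot c)=0$.

By Lemma \ref{calc}, $|(\zeta_i,\nabla\zeta_i)|^\sharp_{0,j}\lesssim2^{-j}$. For fixed $j$ this quantity tends to zero, since it is controlled by the $H^2(\Sp_j)$ norm. As $\omega_j\lesssim2^{j/4}$, we get $\norm{(\zeta_i,\nabla\zeta_i)}_{Y^0_\sharp}\to0$. This contradicts \eqref{apri}.

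For fixed $\alpha$, $\Upsilon_\alpha$ is an oblique derivative problem with coefficients smooth on $\overline\Sp$, with three added unknowns and three added constraints. It has index zero in H\"older spaces and no smooth kernel, so its range contains all smooth data. These are dense in $Y^{1/2}_\sharp\times Z\times\R^3$: in $Z$ we mollify in $s$, and in $Y^{1/2}_\sharp$ we cut off near the edge, truncate the Fourier series smoothly, and approximate each mode. The range is closed, so $\Upsilon_\alpha$ is onto.
\end{proof}

\section{Nonlinear analysis}\label{sec:nonlin}

\subsection{The flow and its normal stress}

We recall the wedge flow of \cite{Moffatt,HS}. Consider a wedge of angle $\theta\in(0,\pi)$ resting on the plane, whose edge has unit tangent $\tau$ and outward horizontal normal $\nu$. Use polar coordinates $(\varrho,\varphi)$ perpendicular to the edge, with $\varphi=0$ on the plane. Set
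\[
\mathsf g(\varphi)=\frac{(\theta-\varphi)\cos(\theta-\varphi)\sin\theta-\theta\cos\theta\sin(\theta-\varphi)}{\theta-\sin\theta\cos\theta},
\]
\[
v=(c\cdot\nu)(\mathsf g'e_\varrho-\mathsf g\,e_\varphi)-(c\cdot\tau)\tau,\qquad\mathsf p=-(c\cdot\nu)\frac{\mathsf g'''+\mathsf g'}\varrho .
\]
We have $(\p_\varphi^2+1)^2\mathsf g=0$, $\mathsf g(0)=\mathsf g(\theta)=\mathsf g''(\theta)=0$ and $\mathsf g'(0)=1$. Hence $(v,\mathsf p)$ solves the Stokes equations, with $v=-c$ on the plane, and with no normal velocity or shear stress on the other face. On that face $e_\varphi\cdot(\mathbb Dv)e_\varphi=0$ and $\varrho=x_3/\sin\theta$, so the normal stress is
\begin{equation}\label{wedge}
\mathsf p=-\frac{2(c\cdot\nu)\sin\theta}{(\theta-\sin\theta\cos\theta)\varrho}=-\frac{(c\cdot\nu)\sin\theta}{G'(\theta)\,x_3}.
\end{equation}

\begin{prop}\label{stress}
After shrinking the radius of $\mathcal O$ independently of $\alpha$, the following hold for $(\eta,P,c)\in\mathcal O$.
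\begin{enumerate}
\item The flow problem \eqref{flow} has a solution $(w,q)\in\mathsf U_\sharp$ with $\norm w_\M\lesssim1$ and $\norm{(\nabla w,q)}_{L^2}^2\lesssim1/\delta$.
\item Its normal stress is
\begin{equation}\label{N}
N=-\frac{\chi(z)\,(c\cdot\nu)\sin\theta}{G'(\theta)\,z}+\widetilde N(\eta,c),
\end{equation}
where $\widetilde N:\mathcal O\to Y^{1/2}_\sharp$ is uniformly smooth.
\end{enumerate}
\end{prop}

\begin{proof}
By a \emph{multiplier} we mean a uniformly smooth map $\mathcal O\to\M$. By Lemma \ref{calc}, smooth functions of $\nabla\F$, $c$, $z/r$ and $\chi$ are multipliers. Also $\nabla^2\F$ and $\nabla\chi$ are uniformly smooth with values in $W^1_\sharp$. We write $\mathcal R$ for any sum of products of a multiplier with a component of $\nabla^2\F$ or $\nabla\chi$. Thus $\mathcal R$ is uniformly smooth with values in $W^1_\sharp$.

\textbf{Step 1:} The linear operator. If $(w,q)\in\mathsf U_\sharp$, then $w\in\M$, and so $\mathbb D_\eta w\in W^1_\sharp$. The first component of $L_\eta(w,q)$ has the form \eqref{data} with
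\[
F=JK^T(\mathbb D_\eta w)(\nabla\F)^{-T}-qI,\qquad f=\mathcal R\,\mathbb D_\eta w,\qquad k=J_0K^TKw .
\]
By Lemma \ref{calc}, $\eta\mapsto L_\eta\in\mathcal L(\mathsf U_\sharp,\mathsf F_\sharp)$ is uniformly smooth. By Theorem \ref{stokes}, the same holds for $\eta\mapsto L_\eta^{-1}$ once $\mathcal O$ is small.

\textbf{Step 2:} An approximate flow. Let $M$ be a constant matrix with positive determinant and third row $(0,0,1)$. It maps $\R\times\{\xi,z>0\}$ onto a wedge as above. Pull back the flow in that wedge by setting
\[
\mathsf w=(\det M)M^{-1}(v\circ M),\qquad\mathsf q=\mathsf p\circ M,\qquad\mathcal T=-M^T\big(S(\mathsf p,v)\circ M\big)M^{-T}.
\]
These are smooth in $(M,c)$, independent of $s$, and homogeneous in $(\xi,z)$ of degrees $0,-1,-1$. For fixed $M$, both $\mathsf w$ and $\mathcal T$ are divergence free, and $\mathsf w$ is tangent to both faces. Moreover $M\mathsf w/\det M=-c$ on $\{z=0\}$, and $\mathcal Te_\xi\cdot\phi=0$ on $\{\xi=0\}$ for tangential $\phi$.

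Now substitute the variable matrix $M=\nabla\F$, and let $(w_0,q_0)=\chi(r)(\mathsf w,\mathsf q)$. Then $w_0\in\Ht$, and $w_0$, $rq_0$ and $r\chi\mathcal T$ are multipliers. The only new terms in their derivatives come from differentiating $M$ or $\chi$. Consequently $\diverge w_0=\mathcal R$, $r\diverge(\chi\mathcal T)=\mathcal R$, and
\[
\frac12\int_\B J\,\mathbb D_\eta w_0:\mathbb D_\eta\phi-\int_\B q_0\diverge\phi=\int_\B(\chi\mathcal T+\mathcal R):\nabla\phi+(r^{-1}\mathcal R+\mathcal R\mathcal R)\cdot\phi .
\]
We integrate the term $\chi\mathcal T:\nabla\phi$ by parts, which produces no boundary term on $\Sp$. We also use that $Kw_0+c=(1-\chi)c$ on $\D$. It follows that the sum of the first three terms of \eqref{flow} at $(w_0,q_0)$ has the form \eqref{data} with
\[
F=\mathcal R,\qquad rf=\mathcal R+r\mathcal R\mathcal R,\qquad k=(1-\chi)J_0K^Tc-\alpha\chi\mathcal Te_z .
\]
The functions $(1-\chi)/(r+\alpha)$ and $\alpha\chi/r^2$ are bounded in $W^2_\sharp$. Indeed, apart from boundedly many rings where $r\asymp1$, their local norms are $O(\min(2^j\alpha,(2^j\alpha)^{-1}))$. Hence this functional, paired with $\diverge w_0$, is a uniformly smooth map $\mathsf r:\mathcal O\to\mathsf F_\sharp$.

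\textbf{Step 3:} The remainder. Write $(w,q)=(w_0,q_0)+(w_1,q_1)$. The flow problem becomes
\[
(w_1,q_1)=-L_\eta^{-1}\big(\mathsf r+\rho\delta\,\mathsf n(w_0+w_1)\big),
\]
where $\mathsf n(w)$ is the datum with $f=K^T(w\cdot\nabla)(Kw)$ and $F,k,g=0$. By the first item of Lemma \ref{calc}, $\mathsf n$ is a bounded quadratic map from $\M$ to $\mathsf F_\sharp$ that depends uniformly smoothly on $\eta$. Since $\rho\delta\to0$, the right side is a contraction on a ball of fixed radius in $\mathsf U_\sharp$. Its fixed point is uniformly smooth on $\mathcal O$.

The first item follows, because $(\nabla w_0,q_0)$ has bounded $L^2$ norm on each of $O(1/\delta)$ rings and vanishes on the others. On $\Sp$, the free face of the wedge defined by $M=\nabla\F$ is parallel to the tangent plane of $\Gamma$, so it has the same $\theta$ and $\nu$. By \eqref{wedge}, $(w_0,q_0)$ contributes to $N$ the first term of \eqref{N} plus the trace of a term $\mathcal R$. The pair $(w_1,q_1)$ contributes the trace of a uniformly smooth element of $W^1_\sharp$. This proves the second item.
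\end{proof}

\subsection{Solvability of \eqref{NS} and the limit $\alpha\to0$}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{main}]
Multiply \eqref{surf} by $\varkappa$ and insert \eqref{N}, recalling that $\lambda'=\delta\chi/z$. The surface problem, with the horizontal position fixed, becomes
\[
\Xi_\alpha(\mathsf x)=\delta\,\widetilde\Xi(\mathsf x),\qquad\mathsf x=(\eta,P,c),\qquad\widetilde\Xi=(\varkappa\widetilde N,0,0).
\]
Both $\Xi_\alpha$ and $\widetilde\Xi$ are uniformly smooth on $\mathcal O$. Let $\mathsf x_*=(\eta_*,P_0,c_0)$ and consider the map
\[
\mathsf x\mapsto\mathsf x-\Upsilon_\alpha^{-1}\big(\Xi_\alpha(\mathsf x)-\delta\,\widetilde\Xi(\mathsf x)\big).
\]
By Lemma \ref{approx} and Theorem \ref{iso}, it moves $\mathsf x_*$ by $O(\delta)$ and its derivative is $O(\norm{\mathsf x-\mathsf x_*}+\delta)$. For small $\alpha$ it is therefore a contraction of a closed ball about $\mathsf x_*$ whose radius does not depend on $\alpha$. The fixed point satisfies
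\begin{equation}\label{close}
\norm{\eta-\eta_*}_{X^2}+|P-P_0|+|c-c_0|\lesssim\delta .
\end{equation}

Define $\Omega_\alpha,\gamma_\alpha,u_\alpha,p_\alpha$ as in Section \ref{sec:flat}, using the flow of Proposition \ref{stress}. The map $\F$ is a $C^1$ embedding of class $H^3$ away from the edge, so these functions have the regularity required of a strong solution. Integrating by parts in \eqref{flow} gives the momentum equation, the vanishing of the shear stress on $\Gamma$, and the Navier condition. The surface problem gives the rest of \eqref{NS}.

Since $\delta=1/\ell+O(1/\ell^2)$, the first item follows from \eqref{close}. By Lemma \ref{calc}, \eqref{close} also gives $\norm{\F-\F_*}_{C^1}\lesssim\delta$, so the second item follows from Lemma \ref{approx}. The third follows from Proposition \ref{stress} and the bound $\norm{\nabla K}_{L^2}\lesssim1$.

Finally, $Q$ is a smooth function of $(\eta,\nabla\eta,c)$. By \eqref{close} and the last item of Lemma \ref{approx},
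\[
|G(\theta)-\lambda(z)\,c\cdot\nu-G(\theta_m)|\lesssim\delta+z\qquad\text{for }z\le3r_0 .
\]
If $z_0$ is small, this region contains all points of $\overline{\Gamma_\alpha}$ with $x_3\le z_0$. In it $x_3=z$, and $\lambda c=\gamma_\alpha\log(1+z/\alpha)+O(\delta)$ by \eqref{lam}. This proves \eqref{CV}.
\end{proof}

\subsection{Quasi-static drops on a slightly tilted plane}\label{sec:tilt}

\begin{proof}[Proof of Theorem \ref{tilt}]
The sessile drop (Section \ref{sec:quoted}) solves \eqref{QS} with $\f=-\g e_3$ and $c=0$. If it has height $a$ and radius $\mathsf R(x_3)$ at height $x_3$, then it is the image of $\B$ under the smooth embedding $y\mapsto(\mathsf R(ay_3)(1-y_3^2)^{-1/2}y',ay_3)$. We show that it is nondegenerate.

Let $\kappa>0$ be the meridian curvature, $\mathrm{II}$ the second fundamental form, and $\p_{\rm co}$ the outward conormal derivative. For a normal displacement $\zeta$, the linearization of \eqref{QS} is
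\begin{equation}\label{jacobi}
-\Delta_\Gamma\zeta-|\mathrm{II}|^2\zeta+\g n_3\zeta=\dot P,\qquad G'(\theta_m)\big(\kappa\cot\theta_m\,\zeta-\p_{\rm co}\zeta\big)=\dot c\cdot\nu,\qquad\int_\Gamma\zeta=0 .
\end{equation}
The translations $n_1=\sin\theta\cos s$ and $n_2=\sin\theta\sin s$ solve it with $\dot P=\dot c=0$. Green's identity for $\zeta$ and $n_i$ gives $\int_{\mathcal C}(\dot c\cdot\nu)\nu=0$, so $\dot c=0$. The Fourier modes in $s$ then decouple.

Write the mode $m\ne0$ as $\phi(\theta)\sin\theta\,e^{ims}$, and let $R$ denote the distance to the axis. Testing the equation with this mode and using the equation for $n_1$, we get
\[
\int_\Gamma\sin^2\theta\,\big(|\nabla_\Gamma\phi|^2+(m^2-1)R^{-2}|\phi|^2\big)=0 .
\]
So only the translations occur among these modes.

The smooth axisymmetric solutions $(\zeta,\dot P)$ of the first equation in \eqref{jacobi} form a two-dimensional space. The vertical translation belongs to it and violates the boundary condition, since $\kappa>0$. The family of sessile drops with angle $\theta_m$, parametrized by the mean curvature $H_0$ at the apex, gives a solution that satisfies the boundary condition. It therefore suffices to show that the derivative of the volume along this family is nonzero. This monotonicity is due to Finn \cite{Finn}, and we include a proof. It is clear for $\g=0$, so let $\g>0$.

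Let $R(\theta)$ and $V(\theta)$ be the radius and the volume of the part of the drop where the inclination is at most $\theta$. Then
\[
R'=\frac{\cos\theta}\kappa,\qquad V'=\frac{\pi R^2\sin\theta}\kappa,\qquad\kappa=\frac{\sin\theta}R+\frac{\g V}{\pi R^2},
\]
the last identity being the vertical force balance. Let a dot denote $-\p/\p H_0$ at fixed $\theta$. Then $\dot\kappa=-b\dot R+\g\dot V/(\pi R^2)$ with $b>0$, and
\[
\dot R'=-\frac{\cos\theta}{\kappa^2}\dot\kappa,\qquad\dot V'+\frac{\g\sin\theta}{\kappa^2}\dot V=\frac{\pi\sin\theta}\kappa\Big(2R+\frac{bR^2}\kappa\Big)\dot R .
\]
Since $\dot V(0)=0$, we have $\dot V>0$ up to and including the first positive zero of $\dot R$.

For $\theta<\pi/2$, regard $\mathsf s=R\sin\theta$ and $H$ as functions of $R$. They satisfy $\p_R\mathsf s=RH$ and $\p_RH=\g\tan\theta$. Differentiating this cooperative system in $H_0$ gives $\p_{H_0}H\ge1$ and $\p_{H_0}\mathsf s\ge R^2/2$. As $\p_{H_0}\mathsf s=R\kappa\dot R$, we obtain $\dot R\ge R/(2\kappa)$ on $(0,\pi/2]$. At a first zero of $\dot R$ in $(\pi/2,\pi)$ we would have $\dot\kappa>0$, and hence $\dot R'>0$, which is impossible. Thus $\dot V(\theta_m)>0$, and the sessile drop is nondegenerate.

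Now form $\Xi_0$ with the sessile drop as the reference, and view it as a map on $C^{2,1/4}(\overline\Sp)\times\R^3$ that depends smoothly on $\f$. Its linearization has index zero and is injective. The implicit function theorem gives solutions of \eqref{QS} depending smoothly on $\f$ near $-\g e_3$. They are smooth by Schauder theory and nondegenerate because invertibility is an open condition. This proves the first item.

For the second, multiply $H=P+\f\cdot x$ by $n'$ and integrate over $\Gamma$. This gives
\[
V\f'=\int_{\mathcal C}(\cos\theta_m-\cos\theta)\,\nu .
\]
If $c_0=0$, then $\theta=\theta_m$ and so $\f'=0$. In general $\theta=\theta_m+c_0\cdot\nu/G'(\theta_m)+O(|c_0|^2)$, while $|c_0|$ and the $C^1$ distance from $\mathcal C$ to the circle of radius $R_0$ are $O(|\f+\g e_3|)$. Hence
\[
V\f'=\frac{\pi R_0\sin\theta_m}{G'(\theta_m)}\,c_0+O(|\f+\g e_3|^2),
\]
which is \eqref{mobility}.
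\end{proof}

\appendix
\section{Analysis tools}

\subsection{Products, composition and extension}\label{sec:calc}

\begin{proof}[Proof of Lemma \ref{calc}]
For $j\ge1$ we have $A_j=\T\times2^{-j}O$, where $O$ is a fixed trapezoid. Put
\[
[f]_m(s)=\sum_{l\le m}2^{-jl}\norm{\nabla^lf(s,\cdot)}_{L^2(2^{-j}O)},
\]
where $\nabla$ includes $\p_s$. Then $\norm f_{m,j}\asymp\norm{[f]_m}_{L^2(\T)}$. The embedding $B^{3/4}_{2,1}(\T)\subset C^{1/4}(\T)$ for Hilbert space valued functions gives $\sup_s[f]_m\lesssim\norm f_{m,j}^\sharp$. The planar embeddings $H^2\subset L^\infty$ and $H^1\subset L^4$ give, for each $s$,
\[
\norm{f(s,\cdot)}_{L^\infty}\lesssim2^j[f]_2,\qquad[fg]_m\lesssim2^j[f]_2[g]_m\quad(m\le2),\qquad[fg]_0\lesssim2^j[f]_1[g]_1 .
\]
Write $T_\sigma(fg)-fg=(T_\sigma f-f)T_\sigma g+f(T_\sigma g-g)$. In each product we estimate the difference in $L^2_s$ and the other factor in $L^\infty_s$. This yields
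\[
\norm{fg}_{m,j}^\sharp\lesssim2^j\norm f^\sharp_{2,j}\norm g^\sharp_{m,j},\qquad\norm{rfg}^\sharp_{0,j}\lesssim\norm f^\sharp_{1,j}\norm g^\sharp_{1,j}.
\]
On $A_0$ the same bounds follow from the three-dimensional Sobolev embeddings. The extension of least norm from $\Sp_j$ to $A_j$ is linear and commutes with rotations, so the first bound with $m=1$ passes to traces. Since $\sum\omega_j2^{-j}\lesssim1$, the first item follows.

By the chain rule, $2^j[\Psi(f)]_2$ is bounded on bounded subsets of $\M^d$. The product estimate and the fundamental theorem of calculus then give $[\Psi(T_\sigma f)-\Psi(f)]_2\lesssim[T_\sigma f-f]_2$. So $\Psi$ and its derivatives map bounded sets to bounded sets, and Taylor's formula in the algebra $\M$ gives the second item.

Let $m_j(s)$ be the mean of $f(s,\cdot)$ over $2^{-j}O$. Poincar\'e's inequality bounds $2^j\norm{f-m_j}_{0,j}$ and $\norm{m_{j+1}-m_j}_{L^2(\T)}$ by $C(\norm{\nabla f}_{0,j}+\norm{\nabla f}_{0,j+1})$. Hence
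\begin{equation}\label{tele}
2^j\norm f_{0,j}\lesssim\norm f_{0,0}+\sum_{i\le j+1}\norm{\nabla f}_{0,i}.
\end{equation}
Applying these estimates also to $T_\sigma f-f$ bounds $\norm f_\M$ and shows that $m_j$ converges in $B^{3/4}_{2,1}(\T)$. Moreover $\sup_{A_j}|f-m_j|\lesssim\norm{\nabla f}^\sharp_{1,j}\to0$. This proves the third item.

Derivatives of $\E_0\eta$ are sums of operators of the form \eqref{E0}, with other kernels, applied to derivatives of $\eta$ of the same order. Such operators are the classical trace liftings, and they map $H^{1/2}$ boundedly to $H^1$. At a point of $A_j$ they sample $\eta$ only where $z\asymp2^{-j}$. Rescaling therefore gives $\norm{\E_0f}_{1,j}\lesssim\sum_{|i-j|\le C}|f|_{1/2,i}$ for each of them. We set
\[
\E\eta=\chi_0(r/4r_0)\,\E_0\big(\chi_0(z/2r_0)\eta\big)+\E_1\big((1-\chi_0(z/2r_0))\eta\big).
\]
Here $\E_1$ is a lifting that is bounded from $H^{l-1/2}$ to $H^l$ for $l=1,2,3$ and has values supported away from the edge. We average it over the rotations so that it commutes with them. This proves the fourth item.
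\end{proof}

\subsection{A convolution estimate}

\begin{lem}\label{conv}
Let $I_j=(2^{-j-3},2^{-j-1})$, and for $d$ supported in $(0,1/8)$ let $\norm d_*=\sum_{j\ge1}\omega_j2^{-j/2}\norm d_{L^2(I_j)}$. Then $\norm{(ae^{-a|\cdot|})*d}_*\lesssim\norm d_*$, uniformly in $a>0$ and $\alpha$.
\end{lem}

\begin{proof}
We may assume that $d$ is supported in $I_i$ and $2^{-i/2}\norm d_{L^2}=1$, so that $\norm d_{L^1}\lesssim1$. The terms with $|j-i|\le3$ are $O(\omega_i)$ by Young's inequality. If $j>i+3$, the kernel is $O(2^i)$ at the relevant distances, so the $j$th term is $O(\omega_j2^{i-j})=O(\omega_i2^{-3(j-i)/4})$. If $j<i-3$, then $\omega_j\le\omega_i$ and the $j$th term is $O(\omega_i\,a2^{-j}e^{-a2^{-j}/C})$. The sum of all terms is $O(\omega_i)$.
\end{proof}

\subsection{Quoted results}\label{sec:quoted}

Besides interior elliptic estimates and the right inverse of the divergence on Lipschitz domains, we use the following three results.

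\emph{Korn's inequality} \cite{DRS}. If $\Omega$ is a bounded John domain and $v\in H^1(\Omega;\R^3)$, then $\inf_A\norm{\nabla v-A}_{L^2}\le C\norm{\mathbb Dv}_{L^2}$, where $A$ ranges over constant skew matrices. The constant depends only on the John constant. It is therefore uniform over uniformly bi-Lipschitz images of $\B$.

\emph{The oblique derivative problem} \cite[Section 6.7]{GT}. Consider a second order elliptic operator on $\overline\Sp$ and a first order boundary operator with nowhere vanishing normal coefficient, both with smooth real coefficients. For $0<\beta<1$ they define a Fredholm operator $C^{2,\beta}\to C^\beta\times C^{1,\beta}$ of index zero, and solutions with smooth data are smooth. The last statement extends to solutions in $C^2(\Sp)\cap C^1(\overline\Sp)$ with $C^{1,\beta}$ boundary values. Indeed, after adding large zeroth order terms to both sides of both equations, such a solution agrees by the maximum principle with the $C^{2,\beta}$ solution given by \cite[Theorem 6.31]{GT}.

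\emph{Sessile drops} \cite[Chapter 3]{Finn}. For $\g>0$ and each apex mean curvature $H_0>0$, the axisymmetric solution of $H=P-\g x_3$ is smooth, has positive meridian curvature, and can be parametrized by $\theta\in[0,\pi]$. For each $\theta_m\in(0,\pi)$ and $V>0$, exactly one of these surfaces encloses the volume $V$ when cut at the angle $\theta_m$. For $\g=0$ the solutions are spheres.

\end{document}
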